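\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm d}
\newcommand\one{\mathbf 1}

\begin{document}

\title{The measurement threshold of all-to-all quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the measurement-induced phase transition of Haar random all-to-all circuits whose outcomes follow the Born rule, a problem left open by Nahum, Roy, Skinner and Ruhman [PRX Quantum 2021]. In the limit of many qubits, a reference qubit remains entangled with the system for all times if and only if less than $5/8$ of the operations are measurements. We find the threshold for every local dimension and prove that the order parameter vanishes there faster than any power.
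\end{abstract}

\maketitle

\section{Introduction}
Random unitary gates spread quantum information over many qubits, much as a sparse generator matrix spreads a message over many checks. Measurements work against them, since each one may reveal and thereby destroy a part of what has been stored. When both are applied at constant rates, simulations show a sharp change at a critical proportion of measurements \cite{LCF,SRN}. Below this point the circuit behaves like an error-correcting code, and above it the circuit forgets its input. The analysis is difficult because the measurement outcomes are not independent noise: the Born rule ties their distribution to the entire circuit. This paper proves that the transition exists in the standard mean-field model and determines its position.

\subsection{Monitored circuits on the complete graph}
We study the model of \cite{NRSR}. Fix $q\ge2$ and $r\in(0,1)$, and put $g=2(1-r)$. The system consists of $n$ qudits of dimension $q$, and operations occur at the points of independent Poisson processes. Each qudit is measured in the standard basis at rate $r$, with the outcome drawn from the Born rule. Each pair of qudits receives an independent Haar random gate from $U(q^2)$ at rate $g/n$. Thus about $n$ operations take place per unit of time, and a fraction $r$ of them are measurements.

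\subsection{The order parameter}
At time zero, let each of the first $k$ qudits be maximally entangled with its own \emph{reference} qudit, and let the others be in the state $|0\rangle$. The circuit never touches the references. Given the circuit and all outcomes up to time $T$, the system and the references are in a pure state. We write $S_{n,k}(T)$ for the expected von Neumann entropy of the references in this state. It measures how much of the input survives, and by concavity it is non-increasing in $T$.

The case $k=1$ is the order parameter of Gullans and Huse \cite{GH2}. Its limits are
\[
\underline s(r)=\lim_{T\to\infty}\liminf_{n\to\infty}S_{n,1}(T),\qquad
\overline s(r)=\lim_{T\to\infty}\limsup_{n\to\infty}S_{n,1}(T).
\]
At the other extreme, $S_{n,n}(T)$ is the entropy of a system started in the maximally mixed state.

\subsection{Results}
Let
\[
r_c=\frac{4q^2-2q-2}{5q^2-q-2}.
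\]
This is $5/8$ for qubits and $7/10$ for qutrits, and it tends to $4/5$ as $q\to\infty$. Throughout, $c$ and $C$ denote positive constants that depend only on $q$ and may change from line to line.

\begin{theorem}\label{thm:main}
Let $q\ge2$ and $r\in(0,1)$.
\begin{enumerate}[(i)]
\item If $r<r_c$, then
\[
\exp\left(-\frac{C}{\sqrt{r_c-r}}\right)\le\underline s(r)\le\overline s(r)\le C\exp\left(-\frac{c}{\sqrt{r_c-r}}\right).
\]
Moreover, $\liminf_{n}S_{n,k}(T)\ge k\exp(-C/\sqrt{r_c-r})$ for all $k\ge1$ and $T>0$.
\item If $r\ge r_c$, then
\[
\lim_{T\to\infty}\limsup_{n\to\infty}\left(S_{n,1}(T)+\frac1nS_{n,n}(T)\right)=0.
\]
For $r>r_c$ the convergence is exponentially fast in $T$.
\end{enumerate}
\end{theorem}

In particular, the order parameter is positive exactly when $r<r_c$. The limit $n\to\infty$ is always taken first. Below the threshold one also expects an entropy of order $n$ that persists for a time exponential in $n$ \cite{GH1,NRSR}. We do not prove this stronger prediction.

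\subsection{Background and related work}
An entanglement transition in noisy fault-tolerant circuits appears in work of Aharonov \cite{Aha}. The transition in random monitored circuits was found by Li, Chen and Fisher \cite{LCF} and by Skinner, Ruhman and Nahum \cite{SRN}, and was recast as a purification transition by Gullans and Huse \cite{GH1}. Replica calculations reduce it to percolation when $q\to\infty$ \cite{BCA,JYVL}. Fidkowski, Haah and Hastings \cite{FHH} analyze purification when the whole system is scrambled between consecutive measurements.

The closest work is that of Nahum, Roy, Skinner and Ruhman \cite{NRSR}. They observe that the all-to-all circuit is locally a tree and falls apart geometrically at $r=4/5$. For \emph{forced} measurements, whose outcomes are fixed in advance, they linearize a recursion on this tree and obtain a critical value of about $0.749$ for qubits. They argue that the circuit has the same critical point as the tree, and they study Born outcomes numerically. Feng, Nahum and Skinner \cite{FNS} treat Born outcomes in circuits that are themselves trees. The tree recursion, its linear stability criterion and the form $\exp(-\mathrm{const}/\sqrt{r_c-r})$ all originate in these two papers, which use the methods of theoretical physics. We are not aware of an earlier proof that $\underline s(r)>0$ for any $r>0$ in the present model, or of an earlier determination of its Born threshold.

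Our route from the circuit to the tree comes from inference on sparse graphs. Van den Brand and Jaafari \cite{BJ}, building on Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ}, study the mutual information of LDGM codes by combining the Nishimori property with pinning. Pinning decouples the free sockets of a random factor graph, so that the effect of attaching new nodes can be computed. We apply this scheme to a tensor network. Pinning goes back to Montanari \cite{Mon} and to Raghavendra and Tan \cite{RT}, and its quantum form is due to Brand\~ao and Harrow \cite{BH}. The link between the Born rule and the Nishimori condition is known in physics, see for instance \cite{ZTVTV}.

\section{Proof Outline}
We first describe the recursion on the tree. A \emph{state} is a density matrix. We write $S(\rho)$ for its entropy and $z(\rho)$ for one minus its largest eigenvalue. A continuous function $f$ on states extends to positive semidefinite matrices by
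\[
\hat f(M)=\tr M\cdot f(M/\tr M),\qquad \hat f(0)=0.
\]
If $f$ is concave, then so is $\hat f$.

By a \emph{law} we mean a unitarily invariant probability measure $\nu$ on the states of one qudit, and we put $\langle f,\nu\rangle=\int f\dd\nu$. Let $\nu_\circ$ be the law of a random pure state, and let $\nu_\bullet$ be the atom at $I/q$. We write $\nu\preceq\nu'$ if $\langle f,\nu\rangle\le\langle f,\nu'\rangle$ for all continuous concave $f$. Invariance and Jensen's inequality give $\nu_\circ\preceq\nu\preceq\nu_\bullet$ for every law $\nu$.

For a Haar random $U\in U(q^2)$, define $V:(\mathbb C^q)^{\otimes3}\to\mathbb C^q$ by
\[
V|i_1i_2i_3\rangle=\sqrt q\,(I\otimes\langle i_3|)\,U|i_1i_2\rangle .
\]
The distribution of $V$ is invariant under unitaries on each of the four copies of $\mathbb C^q$. For independent $\rho_j\sim\nu_j$, define the law $\cG(\nu_1,\nu_2,\nu_3)$ by
\begin{equation}\label{eq:G}
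\langle f,\cG(\nu_1,\nu_2,\nu_3)\rangle=\E\hat f\big(V(\rho_1\otimes\rho_2\otimes\rho_3)V^*\big).
\end{equation}
The matrix on the right has expected trace one, and the trace inside $\hat f$ is the Born weight. The map $\cG$ is weakly continuous, and in each argument it is affine and monotone for $\preceq$.

Put $\mu=g+r$. We define laws $\nu_L^+(t)$ and $\nu_L^-(t)$ for $t\in[0,T]$, which describe what a qudit sees when it looks $L$ gates deep into the future or the past:
\begin{equation}\label{eq:rec}
\begin{aligned}
\nu_{L+1}^+(t)&=e^{-\mu(T-t)}\nu_\bullet+\int_t^Te^{-\mu(s-t)}\Big[r\nu_\circ+g\,\cG\big(\nu_L^+(s),\nu_L^+(s),\nu_L^-(s)\big)\Big]\dd s,\\
\nu_{L+1}^-(t)&=e^{-\mu t}\nu_{\rm in}+\int_0^te^{-\mu(t-s)}\Big[r\nu_\circ+g\,\cG\big(\nu_L^-(s),\nu_L^-(s),\nu_L^+(s)\big)\Big]\dd s.
\end{aligned}
\end{equation}
We need three choices of boundary data. The pairs $(\nu_{\rm in},\nu_0^\pm)=(\nu_\circ,\nu_\circ)$, $(\nu_\circ,\nu_\bullet)$ and $(\nu_\bullet,\nu_\bullet)$ give solutions that we call $\underline\nu$, $\overline\nu$ and $\widetilde\nu$, respectively. The following proposition places the circuit between them.

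\begin{proposition}\label{prop:tree}
For all $k,L\ge1$ and $T>0$,
\begin{gather*}
\liminf_{n\to\infty}S_{n,k}(T)\ge k\langle S,\underline\nu_L^+(0)\rangle,\qquad
\limsup_{n\to\infty}S_{n,1}(T)\le\langle S,\overline\nu_L^+(0)\rangle,\\
\limsup_{n\to\infty}\frac1nS_{n,n}(T)\le\langle S,\widetilde\nu_L^+(T/2)\rangle+\langle S,\widetilde\nu_L^-(T/2)\rangle .
\end{gather*}
\end{proposition}

The first inequality is the delicate one. The rest of the circuit imposes a joint state on the leaves of a neighborhood, and an entangled state might purify the root more than any product state does. Pinning should exclude this. However, cutting a wire changes the model, and the order parameter, unlike a free energy, can be sensitive to a bounded number of such changes. We therefore realize the cut wires as ordinary outputs of a slightly larger circuit, and pin there.

It remains to analyze \eqref{eq:rec}. Set
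\[
\gamma_1=\gamma_2=\frac q{q+1},\qquad\gamma_3=\frac{q-1}q,\qquad u=\frac g\mu=\frac{2(1-r)}{2-r},\qquad\kappa=u(\gamma_1+\gamma_2+\gamma_3),\qquad\Delta=\kappa-1.
\]
Here $u$ is the probability that a qudit is not measured between two gates. The number $\gamma_j$ will be the mean factor by which a gate transmits a small amount of mixedness from its $j$th argument.

\begin{proposition}\label{prop:lower}
If $\kappa>1$, then for every $T$ there is $L$ such that $\langle S,\underline\nu_L^+(0)\rangle\ge\exp(-C/\sqrt\Delta)$.
\end{proposition}

Growth of the mean alone would not prove this, since the growth could come from amplifications too large for a bounded quantity to follow. In Section \ref{sec:lower} we use an exact formula for the action of a gate on states of rank two to construct a subsolution.

For the opposite direction we consider the recursion without time boundaries,
\[
\cR\nu=(1-u)\nu_\circ+u\,\cG(\nu,\nu,\nu).
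\]

\begin{proposition}\label{prop:upper}
Let $\nu$ be a law with $\cR\nu=\nu$. If $\kappa\le1$, then $\nu=\nu_\circ$. If $\kappa>1$, then $\langle z,\nu\rangle\le C\exp(-c/\sqrt\Delta)$. Furthermore, if $\kappa<1$, then $\limsup_L\langle z,\overline\nu_L^+(0)\rangle$ and $\limsup_L\langle z,\widetilde\nu_L^\pm(T/2)\rangle$ decay exponentially in $T$.
\end{proposition}

We prove this in Section \ref{sec:upper}. Since it covers all fixed points, it also excludes a discontinuous transition.

\section{The Born rule and Separability}\label{sec:born}
In this section we express the circuit as a reweighted random tensor network and prove Proposition \ref{prop:tree}. We then derive the theorem from the three propositions.

\subsection{Preliminaries and Notation}
A \emph{network} consists of finitely many gates and wires. Each gate has two input and two output sockets, and each socket holds one end of a wire. Every other wire end is declared either \emph{open} or \emph{capped}. We place independent Haar unitaries on all gates and all wires, place $|0\rangle$ on each capped end, and contract. The result is a random vector $\Psi$ with one qudit for each open end.

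For a set $A$ of open ends, let $M_A$ be the partial trace of $\Psi\Psi^*/\E\|\Psi\|^2$ over the other open ends. Averaging over the unitaries on the wires gives
\begin{equation}\label{eq:mean}
\E M_A=q^{-|A|}I.
\end{equation}
The \emph{state of $A$} is the random state $\rho_A$ whose distribution is given by $\E f(\rho_A)=\E\hat f(M_A)$. For a random network, these definitions apply conditionally on the network. In the language of \cite{BJ,CKPZ}, the Haar measure is the null model, $\|\Psi\|^2$ is the partition function, and $\rho_A$ belongs to the teacher-student model.

A matrix on several qudits is \emph{separable} if it is a non-negative combination of pure product states. We write $d(M)$ for the trace norm distance of $M$ from the cone of separable matrices. This function is homogeneous of degree one and invariant under single-qudit unitaries.

\subsection{The Nishimori property}
The \emph{layout} of a circuit is the list of times and places of its operations. It defines a network as follows. We cut the world line of a qudit at each measurement and cap both new ends. We cap the initial ends of the qudits that start in $|0\rangle$. The remaining initial ends represent the references and are open, as are all final ends.

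\begin{lemma}\label{lem:nishimori}
Fix the layout. After independent Haar rotations of the individual qudits, the joint state of the references and the system at time $T$ is distributed as the state of the open ends of the network.
\end{lemma}
\begin{proof}
Let $\Psi_m$ be the unnormalized final vector for the sequence $m$ of outcomes. By the Born rule, a function $f$ of the final state has expectation $\sum_m\E\hat f(\Psi_m\Psi_m^*)$. The vector $\Psi_m$ vanishes unless equal values appear at the two ends of each doubly capped wire. For every other $m$, we absorb unitaries that carry the outcomes to $|0\rangle$ into the adjacent gates or rotations. This shows that $\Psi_m$ has the same distribution as $\Psi_0$. The expectation is therefore proportional to $\E\hat f(\Psi_0\Psi_0^*)$, and $f=1$ identifies the constant. The additional unitaries on the wires are absorbed in the same way, except on doubly capped wires. There they contribute independent scalar factors, which cancel in the normalization.
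\end{proof}

\subsection{Cutting a network}
Let $\cB$ be a fixed network with disjoint sets $A$ and $\partial$ of open ends. Let $\cE$ be a possibly random network with $|\partial|$ distinguished open ends, whose matrix we call $M_\partial$. We glue the two networks along these ends. By \eqref{eq:mean}, the matrix of $A$ in the glued network is distributed as $\cK(M_\partial)$, where
\[
\cK(X)=\frac{q^{|\partial|}}{\E\|\Psi_\cB\|^2}\,\tr'\big(\Psi_\cB X\Psi_\cB^*\big).
\]
Here $\Psi_\cB$ is viewed as a map from $\partial$ to the other open ends of $\cB$, and $\tr'$ traces out those that are not in $A$. The random map $\cK$ is linear, positive, bounded and independent of $M_\partial$.

As a special case, attach three independent networks to three sockets of a gate. The state of the fourth socket then has the law \eqref{eq:G}, where the third argument belongs to the socket on the same side of the gate. This holds on either side, because the transpose of $U$ is Haar distributed.

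\begin{lemma}\label{lem:cut}
Let $f$ be continuous and concave on the states of $A$. Let $f_{\rm open}$ and $f_{\rm cap}$ be the values of $\E f(\rho_A)$ in $\cB$ with $\partial$ left open and with $\partial$ capped. For every $\eps>0$ there is $K=K(\cB,f,\eps)$ such that in the glued network
\[
f_{\rm cap}-\eps-K\E d(M_\partial)\le\E f(\rho_A)\le f_{\rm open}.
\]
\end{lemma}
\begin{proof}
The function $\varphi(X)=\E\hat f(\cK(X))$ is continuous, concave and homogeneous, and $\E f(\rho_A)=\E\varphi(M_\partial)$. Jensen's inequality and \eqref{eq:mean} give the upper bound. By unitary invariance, $\varphi$ equals $f_{\rm cap}$ on every pure product state. Hence $\varphi\ge f_{\rm cap}$ on all separable states. By compactness, $\varphi(X)\ge(f_{\rm cap}-\eps)\tr X-Kd(X)$ for some $K$ and all positive semidefinite $X$. Now take expectations.
\end{proof}

\subsection{Pinning and Separability}
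The next lemma is a form of the pinning argument of Brand\~ao and Harrow \cite{BH}. We include the short proof.

\begin{lemma}\label{lem:pin}
Fix $k$. For any state $\rho$ on $n$ qudits, the marginal $\rho'$ on a uniformly random $k$-tuple of distinct qudits satisfies $\E d(\rho')=O(n^{-1/2})$, uniformly in $\rho$.
\end{lemma}
\begin{proof}
Choose a single-qudit measurement with finitely many outcomes whose statistics determine the state. Its $k$-fold tensor power has the same property. Measure all qudits in a uniformly random order and call the outcomes $X_1,\dots,X_n$. All entropies below are conditional on the order.

By exchangeability, $h_j=H(X_{j+1}\mid X_1,\dots,X_j)$ is non-increasing in $j$, and $0\le h_j\le C$. Given $X_1,\dots,X_j$, the relative entropy of the distribution of $(X_{j+1},\dots,X_{j+k})$ with respect to the product of its marginals has expectation $\sum_{i<k}(h_j-h_{j+i})$. The sum of these numbers over $0\le j\le n-k$ is at most $Ck^2$, so one of them is $O(1/n)$. For that $j$, Pinsker's inequality and the choice of the measurement show that the conditional state of the next $k$ qudits has expected distance $O(n^{-1/2})$ from the product of its marginals. Averaging over the first $j$ qudits and their outcomes recovers $\rho'$, and $d$ is convex.
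\end{proof}

We apply this to a circuit from which some pieces of world lines are missing. Fix an integer $v$ and times $a_1,\dots,a_j,b_1,\dots,b_l\in(0,T)$. A \emph{circuit with stubs} has $n-v$ world lines on $[0,T]$, one on each $[0,a_i]$ and one on each $[b_i,T]$. Each line is measured at rate $r$, and any two lines present at the same time receive gates at rate $g/n$. The ends at time $0$ are capped. The ends at time $T$ and the \emph{inner ends}, at the times $a_i$ and $b_i$, are open.

\begin{lemma}\label{lem:stubs}
The matrix $M$ of the inner ends satisfies $\E d(M)\to0$ as $n\to\infty$. If some inner ends are capped, the same holds for the matrix of the remaining ones.
\end{lemma}
\begin{proof}
Consider an ordinary circuit on $n-v+j+2l$ qudits, all starting in $|0\rangle$, with gate rate $g/n$ per pair. Fix distinct qudits $x_1,\dots,x_j,y_1,\dots,y_l$, and let $M'$ be the matrix of their final ends. Lemmas \ref{lem:nishimori} and \ref{lem:pin} and permutation symmetry give $\E d(M')\to0$.

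Let $\cA$ be the following event for the layout.
\begin{itemize}
\item Each $x_i$ takes part in no operation after time $a_i$.
\item Each $y_i$ takes part in exactly one operation. This is a gate before time $b_i$, and the partner $y_i'$ takes part in no other operation before $b_i$.
\item The qudits $x_i,y_i,y_i'$ are all distinct.
\end{itemize}
The probability of $\cA$ tends to $\prod_ie^{-\mu(T-a_i)}\prod_igb_ie^{-\mu(T+b_i)}>0$. Hence $\E[d(M')\mid\cA]\to0$.

Condition on $\cA$, on the partners and on the times of these $l$ gates. The operations that $\cA$ does not restrict still form independent Poisson processes. Thus the network is that of a circuit with stubs, where $x_i$ supplies the stub on $[0,a_i]$ and $y_i'$ the stub on $[b_i,T]$. The only addition is one gate at each inner end $b_i$, with two capped inputs and one open output. Such a gate prepares a Haar random vector on two qudits, which is almost surely invertible as a $q\times q$ matrix.

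Consequently $M'$ is distributed as $FMF^*$. Here $F$ is a tensor product of invertible matrices, is independent of $M$, and has a distribution that does not depend on $n$. Conjugation by $F^{-1}$ preserves separability, so $d(M')\ge\|F^{-1}\|^{-2}d(M)$. Since $\E\|F^{-1}\|^{-2}>0$, we obtain $\E d(M)\to0$. Finally, capping an end is the bounded linear map $M\mapsto q\langle0|M|0\rangle$, which preserves separability.
\end{proof}

\subsection{The tree approximation}
A \emph{ray} is a point on a world line together with a direction in time. We follow a ray until it meets an operation or a time boundary. If it meets a gate, it has three children that start at this gate. Two continue in the same direction along the two qudits, and the third runs along the partner in the opposite direction.

Start from a bounded number of rays of generation zero on distinct qudits, and follow all rays of generation less than $L$. The gates and wires that we find form a network $\cB$. The rays of generation $L$ mark the set $\partial$ of wires that join it to the rest $\cE$.

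A ray meets measurements at rate $r$. If $v$ qudits have been seen so far, it meets gates with a new partner at rate $g(1-v/n)$, and other gates at rate at most $gv/n$. The expected number of rays is bounded. So with probability $1-o(1)$ all partners are new, and the exploration, including its times, converges in total variation to a collection of independent trees in which the rates are $r$ and $g$. Conditioning on the first event along a ray shows that the state at the root of such a tree obeys \eqref{eq:rec}. Capped and open leaves in generation $L$ correspond to $\nu_0^\pm=\nu_\circ$ and $\nu_0^\pm=\nu_\bullet$.

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Explore from the $k$ references, and let $A$ be the set of their ends. By Lemma \ref{lem:nishimori} we have $S_{n,k}(T)=\E S(\rho_A)$. Condition on an exploration in which all partners are new. It has exposed one time interval on each qudit that it visited, and the Poisson processes outside these intervals are unaffected. Hence $\cE$ is a circuit with stubs. Each of its inner ends either lies in $\partial$ or is capped by a measurement. Lemma \ref{lem:stubs} gives $\E d(M_\partial)\to0$.

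By Lemma \ref{lem:cut}, all limit points of the conditional expectation of $S(\rho_A)$ lie between the values for $\cB$ with $\partial$ capped and with $\partial$ open. In both cases the $k$ trees are disconnected, so their entropies add. Since $S$ is bounded, the convergence of the exploration and Fatou's lemma give the first two inequalities.

For the third, let $R$ be the set of all $n$ references. Obtain $\cN_j$ from the network by cutting the first $j$ world lines at time $T/2$ and capping the new ends. Then $\E S(\rho_R)$ equals $S_{n,n}(T)$ in $\cN_0$. It equals zero in $\cN_n$, where $R$ is disconnected from all other open ends.

Obtain $\cN_j'$ from $\cN_{j-1}$ by cutting line $j$ at time $T/2$ and leaving the set $D$ of the two new ends open. The state of $\cN_{j-1}$ arises from that of $\cN_j'$ by measuring $D$ in a random maximally entangled basis. The state of $\cN_j$ arises by measuring $D$ in a random product basis. Because the state of all open ends is pure, concavity and Holevo's bound show that any measurement of $D$ lowers the expected entropy of $R$ by an amount in $[0,S(\rho_D)]$. Thus the values of $\E S(\rho_R)$ in $\cN_{j-1}$ and $\cN_j$ differ by at most $\E S(\rho_D)$. This is at most the sum of the expected entropies of the two ends.

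For each of these ends we explore to depth $L$ and apply the upper bound of Lemma \ref{lem:cut}. The cuts in the lines $1,\dots,j-1$ can only replace subtrees by caps, which lowers the law at the root in the order $\preceq$. So the difference is at most $\sum_\pm\langle S,\widetilde\nu_L^\pm(T/2)\rangle+o(1)$, uniformly in $j$. Summing over $j$ completes the proof.
\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We have
\[
\kappa=\frac{2(1-r)}{2-r}\cdot\frac{3q^2-1}{q(q+1)}.
\]
Thus $\kappa=1$ exactly when $r=r_c$, and otherwise $c\le\Delta/(r_c-r)\le C$. The lower bounds in (i) now follow from Propositions \ref{prop:tree} and \ref{prop:lower}.

The laws $\cR^L\nu_\bullet$ decrease in the order $\preceq$. Since concave functions determine a law, compactness shows that they converge weakly to a fixed point $\nu$ of $\cR$. Fix $L$ and let $T\to\infty$. With probability tending to one, the tree grown from time $T/2$ meets neither time boundary, and the tree grown from time $0$ does not reach $T$. In the latter tree, the boundary at $0$ only replaces subtrees by caps. Hence
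\[
\langle S,\widetilde\nu_L^\pm(T/2)\rangle\to\langle S,\cR^L\nu_\bullet\rangle,\qquad
\limsup_{T\to\infty}\langle S,\overline\nu_L^+(0)\rangle\le\langle S,\cR^L\nu_\bullet\rangle .
\]
Now let $L\to\infty$. As $S\le C\sqrt z$, we have $\langle S,\nu\rangle\le C\langle z,\nu\rangle^{1/2}$. Propositions \ref{prop:tree} and \ref{prop:upper} therefore give the upper bound in (i) and the limit in (ii). The last part of Proposition \ref{prop:upper} gives the exponential rate in the same way.
\end{proof}

\section{The lower bound}\label{sec:lower}
\subsection{A single gate}
Write $v_{i_1i_2i_3}=V|i_1i_2i_3\rangle$. These vectors have squared length at most $q$. Let $P$ be the projection onto the orthogonal complement of $v_{000}$, and put
\[
y=|v_{000}|^2,\qquad\xi_1=|Pv_{100}|^2,\qquad\xi_2=|Pv_{010}|^2,\qquad\xi_3=|Pv_{001}|^2.
\]
The variable $y/q$ has the distribution $\mathrm{Beta}(q,q^2-q)$. In particular $\E[1/y]<\infty$.

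\begin{lemma}\label{lem:gamma}
We have $\E\xi_j=\gamma_j$ for $j=1,2,3$. Moreover, let $P'$ be a projection of rank $q-1$ that is determined by $U|00\rangle$. Then $\E|P'v_{i_1i_2i_3}|^2\le\gamma_1$ whenever $(i_1,i_2)\ne(0,0)$.
\end{lemma}
\begin{proof}
Let $(i_1,i_2)\neq(0,0)$. Given $\psi=U|00\rangle$, the vector $U|i_1i_2\rangle$ is uniform on the unit sphere of $\psi^\perp$. Therefore
\[
\E\big[v_{i_1i_2i_3}v_{i_1i_2i_3}^*\mid\psi\big]=\frac{qI-v_{00i_3}v_{00i_3}^*}{q^2-1}.
\]
Taking the trace against $P'$ gives the bound $q(q-1)/(q^2-1)=\gamma_1$. Equality holds if $i_3=0$ and $P'=P$. The direction of $v_{001}$ is uniform and independent of its length and of $v_{000}$, and $\E|v_{001}|^2=1$. Hence $\E\xi_3=(q-1)/q$.
\end{proof}

Let $F_1,F_2,F_3$ be the $q\times2$ matrices with first column $v_{000}$ and second column $v_{100},v_{010},v_{001}$, respectively. Fix $j$. Almost surely $F_j^*F_j$ has eigenvalues $\alpha>\beta>0$. We put
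\[
\ell=\ln\frac\alpha\beta,\qquad W=\frac{\alpha\beta}{2(\alpha-\beta)},\qquad k_j(w)=\E\big[W\one\{|w|<\ell\}\big].
\]
The distribution of $F_j$ is invariant under right multiplication by $U(2)$. So given $\alpha$ and $\beta$, the variable $y$ is uniform on $[\beta,\alpha]$. Also, $y\xi_j=\det F_j^*F_j=\alpha\beta$. The substitution $w=\ln(y^2/(\alpha\beta))$ now gives, for every $h\ge0$,
\begin{equation}\label{eq:k}
\E\big[\xi_j\,h(\ln(y/\xi_j))\big]=\int h(w)k_j(w)\dd w .
\end{equation}
Thus $k_j$ is an even density of total mass $\gamma_j$. Its second moment is finite, because $\xi_j\le q$ and $\E\ln^2y<\infty$.

A state of rank two with eigenvalues $p_0>p_1>0$ has \emph{gap} $x=\ln(p_0/p_1)$. For $\Lambda>0$, let $\tau_\Lambda$ be the law on such states under which the gap has density proportional to $\sinh(x)\sin(\pi x/\Lambda)$ on $(0,\Lambda)$. Let $\cG_j(\nu)$ denote the value of $\cG$ with $\nu$ in place $j$ and $\nu_\circ$ in the other two places. The sine profile with a cutoff is borrowed from the theory of travelling fronts \cite{BD}.

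\begin{lemma}\label{lem:sine}
We have $\cG_j(\tau_\Lambda)\ge(1-C\Lambda^{-2})\gamma_j\tau_\Lambda$ as measures.
\end{lemma}
\begin{proof}
Suppose that the input has gap $x$, and condition on $\alpha$ and $\beta$. The output matrix $F_j\operatorname{diag}(p_0,p_1)F_j^*$ has two non-zero eigenvalues, whose product is $Q=p_0p_1\alpha\beta$. Its trace
\[
Z=p_0y+p_1(\alpha+\beta-y)
\]
is uniform on an interval of length $(p_0-p_1)(\alpha-\beta)$. The gap $x'$ of the output satisfies $Z=2\sqrt Q\cosh(x'/2)$, and it ranges from $|x-\ell|$ to $x+\ell$. After weighting by $Z$, the density of $x'$ on this range is
\[
\frac{Z\cdot\mathrm dZ/\mathrm dx'}{(p_0-p_1)(\alpha-\beta)}=\frac{Q\sinh x'}{(p_0-p_1)(\alpha-\beta)}=W\,\frac{\sinh x'}{\sinh x},
\]
where we used $(p_0-p_1)/(p_0p_1)=2\sinh x$.

Put $\omega=\pi/\Lambda$. The condition $|x-\ell|<x'<x+\ell$ is symmetric in $x$ and $x'$. Up to the normalizing constant of $\tau_\Lambda$, the density of the gap under $\cG_j(\tau_\Lambda)$ at $x'\in(0,\Lambda)$ is therefore
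\[
\sinh(x')\,\E\left[W\int_{|x'-\ell|}^{x'+\ell}\sin(\omega x)\one\{x\le\Lambda\}\dd x\right].
\]
If $\ell\le\Lambda$, dropping the indicator can only lower the integral, since $\sin(\omega x)\le0$ on $[\Lambda,2\Lambda]$. The integral is then at least
\[
\frac2\omega\sin(\omega x')\sin(\omega\ell)\ge2\ell\Big(1-\frac{\omega^2\ell^2}6\Big)\sin(\omega x').
\]
If $\ell>\Lambda$, the last expression is negative and is again a lower bound. Taking expectations shows that the density is at least
\[
\sinh(x')\sin(\omega x')\int\Big(1-\frac{\omega^2w^2}2\Big)k_j(w)\dd w ,
\]
which proves the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
We have $0<\Delta<2$. Choose $\Lambda=C\Delta^{-1/2}$ with $C$ large and $\eta_0=c\Delta$ with $c$ small. For $\eta\in[0,1]$ write
\[
[\eta]=\eta\tau_\Lambda+(1-\eta)\nu_\circ .
\]
These laws increase with $\eta$ in the order $\preceq$.

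Let $\eta_1,\eta_2,\eta_3\le\eta_0$, and expand $\cG([\eta_1],[\eta_2],[\eta_3])$ in each argument. The term $\cG_j(\tau_\Lambda)$ has weight at least $(1-\eta_0)^2\eta_j$. We apply Lemma \ref{lem:sine} to these three terms and bound all remaining mass from below by $\nu_\circ$. By the choice of $\Lambda$ and $\eta_0$, this gives
\begin{equation}\label{eq:step}
\cG([\eta_1],[\eta_2],[\eta_3])\succeq\Big[\kappa^{-1/3}\sum_j\gamma_j\eta_j\Big].
\end{equation}

Next we choose a profile in time. Let $a=2g\gamma_1\kappa^{-2/3}$ and $b=g\gamma_3\kappa^{-2/3}$, so that $a+b=\mu\kappa^{1/3}$. Put $\eps=\min\{b,\,a+b-\mu\}$, which is at least $c\Delta$, and define
\[
\phi^-(t)=1-e^{-\eps t},\qquad\phi^+(t)=\phi^-(t)+\frac\eps b\,e^{-\eps t}.
\]
Both functions take values in $[0,1]$. Direct computation gives
\[
\dot\phi^-=b(\phi^+-\phi^-),\qquad-\dot\phi^++b(\phi^+-\phi^-)=\eps(\phi^+-\phi^-)\le\eps\phi^+ .
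\]
Since $\mu\le a+b-\eps$, it follows that
\[
\dot\phi^-+\mu\phi^-\le a\phi^-+b\phi^+,\qquad -\dot\phi^++\mu\phi^+\le a\phi^++b\phi^- .
\]
Integrating with $\phi^-(0)=0$ and $\phi^+(T)\le1$, we obtain
\begin{equation}\label{eq:profile}
\begin{aligned}
\phi^+(t)&\le e^{-\mu(T-t)}+\int_t^Te^{-\mu(s-t)}\big(a\phi^+(s)+b\phi^-(s)\big)\dd s,\\
\phi^-(t)&\le\int_0^te^{-\mu(t-s)}\big(a\phi^-(s)+b\phi^+(s)\big)\dd s .
\end{aligned}
\end{equation}

Say that level $L$ \emph{has strength} $\theta\in(0,\eta_0]$ if $\underline\nu_L^\pm(t)\succeq[\theta\phi^\pm(t)]$ for all $t\in[0,T]$. In that case \eqref{eq:rec}, \eqref{eq:step} and \eqref{eq:profile}, together with $\nu_\bullet\succeq[1]$, show that level $L+1$ has strength $\min\{\eta_0,\kappa^{1/3}\theta\}$.

It remains to start the iteration. For $L\ge1$, the first term in \eqref{eq:rec} gives $\underline\nu_L^+(t)\succeq[\eta_0e^{-\mu T}]$. By \eqref{eq:step}, it follows that $\underline\nu_2^-(t)\succeq[\delta t]$ for some $\delta=\delta(q,r,T)>0$. As $\phi^-(t)\le\eps t$, level $2$ has positive strength. Hence some level $L$ has strength $\eta_0$.

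A state of rank two with gap at most $\Lambda$ has entropy at least $e^{-\Lambda}/2$. Since $\phi^+(0)=\eps/b$, we conclude that
\[
\langle S,\underline\nu_L^+(0)\rangle\ge\frac{\eta_0\eps}{2b}\,e^{-\Lambda}\ge c\Delta^2e^{-\Lambda}\ge\exp(-C/\sqrt\Delta).
\]
This proves the proposition. \qed

\section{The upper bound}\label{sec:upper}
\subsection{Two estimates for a gate}
Fix states $\rho_1,\rho_2,\rho_3$. Let $p_{j,0}\ge p_{j,1}\ge\cdots$ be the eigenvalues of $\rho_j$, and put $z_j=z(\rho_j)$. By invariance we may assume that the states are diagonal. The matrix in \eqref{eq:G} is then
\begin{equation}\label{eq:M}
M=\sum_{i_1,i_2,i_3}p_{1,i_1}p_{2,i_2}p_{3,i_3}\,v_{i_1i_2i_3}v_{i_1i_2i_3}^*.
\end{equation}
The first estimate shows that the linearized recursion is an upper bound for all inputs, with a quadratic loss.

\begin{lemma}\label{lem:linear}
We have $\E\hat z(M)\le\gamma_1z_1+\gamma_2z_2+\gamma_3z_3-cz_3^2$.
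\end{lemma}
\begin{proof}
The quantity $\hat z(M)$ is the minimum of $\tr P'M$ over all projections $P'$ of rank $q-1$. The matrix $M'=\sum_ip_{3,i}v_{00i}v_{00i}^*$ is determined by $U|00\rangle$. We choose $P'$ optimal for $M'$. The terms of \eqref{eq:M} with $(i_1,i_2)\ne(0,0)$ have total weight at most $z_1+z_2$. So Lemma \ref{lem:gamma} gives
\[
\E\hat z(M)\le\E\hat z(M')+\gamma_1(z_1+z_2).
\]
Let $e=v_{000}/|v_{000}|$. The largest eigenvalue of $M'$ is at least
\[
\frac{|M'e|^2}{e^*M'e}\ge e^*M'e+\frac{|PM'e|^2}q.
\]
Hence $\hat z(M')\le\tr PM'-|PM'e|^2/q$. The first term has mean $\gamma_3z_3$. For the second we write
\[
PM'e=\sum_{i\ge1}p_{3,i}\,(v_{00i}^*e)\,Pv_{00i}.
\]
Given $e$ and their lengths, the vectors $v_{00i}$, $i\ge1$, have independent uniform directions. The summands are then independent, and reflection in $e^\perp$ shows that they have mean zero. Therefore $\E|PM'e|^2=c\sum_{i\ge1}p_{3,i}^2\ge cz_3^2/q$.
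\end{proof}

To obtain the bound near the threshold, we weight the small eigenvalues according to their order of magnitude. For $\Lambda\ge2$ let
\[
h(x)=2+\tanh(1+x/\Lambda),\qquad f(s)=s\,h(-\ln s),\qquad f(0)=0 .
\]
Evaluating $h$ and its derivatives at $-\ln s$, we have
\[
f'(s)=h-h'>0,\qquad sf''(s)=h''-h'\le0,\qquad f(s)-sf'(s)=sh'\in[0,s].
\]
So $f$ is increasing and concave on $[0,\infty)$, and $f(s)\le3s$. For a state $\rho$ with eigenvalues $p_0\ge p_1\ge\cdots$ we define
\[
\Phi(\rho)=\sum_{i\ge1}f(p_i)\le3z(\rho).
\]

\begin{lemma}\label{lem:log}
With constants that do not depend on $\Lambda$,
\[
\E\hat\Phi(M)\le\sum_{j=1}^3\Big(\gamma_j\Phi(\rho_j)-\frac c{\Lambda^2}\big(z_j-qe^{-\Lambda}\big)\Big)+C(z_1+z_2+z_3)^2 .
\]
\end{lemma}
\begin{proof}
Let $Z=\tr M$ and $\zeta=z_1+z_2+z_3$, so that $Z\le y+q\zeta$. By Cauchy interlacing, the $q-1$ smallest eigenvalues of $M$ are bounded termwise by those of $PMP$ on the range of $P$. Thus $\hat\Phi(M)\le Z\tr f(PMP/Z)$.

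By \eqref{eq:M}, the matrix $PMP$ is a sum of matrices of rank one, indexed by $\iota=(i_1,i_2,i_3)\ne(0,0,0)$. Their traces are
\[
s_\iota=p_{1,i_1}p_{2,i_2}p_{3,i_3}|Pv_\iota|^2 .
\]
The eigenvalues of such a sum majorize these traces, which form the diagonal of the associated Gram matrix. Since $f$ is concave and $f(0)=0$, we get
\[
\hat\Phi(M)\le\sum_\iota Zf(s_\iota/Z).
\]

The terms with at least two non-zero indices contribute at most $C\zeta^2$, because $f(s)\le3s$. For the other terms, note that $Z\mapsto Zf(s/Z)$ is increasing and concave, and that its derivative at $y$ is at most $s/y$. Hence
\[
Zf(s/Z)\le yf(s/y)+q\zeta s/y .
\]
Using $\E[1/y]<\infty$, the monotonicity of $f$ and \eqref{eq:k}, we arrive at
\begin{equation}\label{eq:Phi}
\E\hat\Phi(M)\le\sum_{j=1}^3\sum_{i\ge1}p_{j,i}\int h(w-\ln p_{j,i})\,k_j(w)\dd w+C\zeta^2 .
\end{equation}

For $X\ge0$ and real $Y$ we have
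\[
\tanh(X+Y)+\tanh(X-Y)=\frac{2\sinh2X}{\cosh2X+\cosh2Y}\le2\tanh X .
\]
If $1\le X\le2$, the two sides of the inequality differ by at least $c\min\{Y^2,1\}$. As $k_j$ is an even density of mass $\gamma_j$, it follows for all $x\ge0$ that
\[
\int h(x+w)k_j(w)\dd w\le\gamma_jh(x)-c\Lambda^{-2}\one\{x\le\Lambda\}.
\]
We insert this into \eqref{eq:Phi} and use $\sum_{i\ge1}p_{j,i}\one\{p_{j,i}\ge e^{-\Lambda}\}\ge z_j-qe^{-\Lambda}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Let $\cR\nu=\nu$, and put $m=\langle z,\nu\rangle$ and $m_2=\langle z^2,\nu\rangle$. Lemma \ref{lem:linear} gives
\[
m\le\kappa m-cu\,m_2 .
\]
If $\kappa\le1$, then $m_2=0$ and $\nu=\nu_\circ$.

Suppose that $\kappa>1$ and $m>0$. Then $u>1/3$, and the same inequality gives $m_2\le C\Delta m$. We apply Lemma \ref{lem:log} with $\Lambda=\ln(4q/m)\ge2$. Since $\Phi$ vanishes on pure states and $qe^{-\Lambda}=m/4$, we obtain
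\[
\langle\Phi,\nu\rangle\le\kappa\langle\Phi,\nu\rangle-\frac{cm}{\Lambda^2}+Cm_2 .
\]
As $\langle\Phi,\nu\rangle\le3m$, this implies $\Lambda^{-2}\le C\Delta$. In other words, $m\le4q\exp(-c/\sqrt\Delta)$.

Finally, suppose that $\kappa<1$. Choose $\sigma\in(0,\mu)$ such that $\kappa'=\kappa\mu/(\mu-\sigma)<1$. Let $\chi(t)=e^{-\sigma(T-t)}$ for the solution $\overline\nu$, and $\chi(t)=e^{-\sigma t}+e^{-\sigma(T-t)}$ for the solution $\widetilde\nu$. In both cases $\chi(s)\le e^{\sigma|s-t|}\chi(t)$, and the boundary term in \eqref{eq:rec} contributes at most $\chi(t)$ to the mean of $z$. Lemma \ref{lem:linear} and induction on $L$ therefore give
\[
\langle z,\nu_L^\pm(t)\rangle\le\frac{\chi(t)}{1-\kappa'}+\kappa^L .
\]
Letting $L\to\infty$ proves the exponential decay. \qed

\end{document}
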